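# A Polynomial-Time Approximation Scheme for the Traveling Salesman Problem with Arbitrary Disk Neighborhoods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain a polynomial-time approximation scheme for the problem of finding a shortest closed curve meeting each of $n$ given disks in the plane. The disks may have arbitrary radii and may overlap arbitrarily. To our knowledge, only constant-factor approximations had been published, even for unit disks. The scheme extends to tours that must meet a prescribed number of the disks, and it yields a $(1+\varepsilon)$-approximation for lawn mowing with a circular cutter.

## 1 Introduction

The Euclidean traveling salesman problem admits a polynomial-time approximation scheme (PTAS), as shown by Arora [4] and Mitchell [23]. A natural generalization, introduced by Arkin and Hassin [3], replaces each point by a region and asks for a shortest tour meeting all regions. When the regions are disks, it is also known as the *close-enough* traveling salesman problem [18]. Dumitrescu and Mitchell [11] gave a PTAS for disjoint disks of comparable size, and Mitchell [24] extended it to disjoint fat regions of arbitrary size. Much less is known when the disks overlap. For unit disks, constant ratios were obtained in [11, 12]. For arbitrary radii, the first constant ratio is due to Dumitrescu and Tóth [13]. This leaves the following question:

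> *Does the traveling salesman problem with disk neighborhoods admit a PTAS when no restriction is placed on radii or overlaps?*

We show that it does.

The schemes above cut the plane recursively and record which regions must be visited on either side of a cut. Disjointness guarantees that only a few regions need to be recorded. With overlaps, a single cell can meet all $n$ disks, and a short piece of the tour can be nearly tangent to disks of $\Theta(\log n)$ different scales.

Galby, Munaro and Yang [17] met a similar difficulty in packing problems. Building on [7, 14, 16], they rank fat objects by size, lay down nested shifted grids, and give up the objects lying on grid lines that are too coarse for them. Each cell then receives a bag containing the larger objects that meet it. Their key observation is that such a bag may be huge, provided that a solution can interact with it in only polynomially many ways. In their setting, this holds because bags have bounded independence number.

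We carry this idea over to tours. Two new ingredients are needed. First, a tour meets many disks of a bag, so independence no longer bounds the number of interactions. We use the curvature of the disks instead. Second, the disks on a grid line cannot simply be given up, and we have to show that serving them is cheap.

### 1.1 Our results

Our main result, proved in Section 6.1, is the following. The classical problem is the case $q=n$.

**Theorem 1.** *There is a deterministic algorithm that, given $n$ disks in the plane, an integer $1\le q\le n$ and $\varepsilon>0$, returns in time $2^{O(1/\varepsilon^2)}n^{O(1/\varepsilon)}$ a tour meeting at least $q$ of the disks whose length is at most $1+\varepsilon$ times the optimum.*

In Section 3, we show that all large disks met by a tour inside a square of side $t$ can be replaced by $O(M)$ *proxy* disks. The proxies are described by $O(M)$ bits in total, and the replacement lengthens the tour by $O(t/M)$. Since there are $O(\log n)$ scales, we need $M$ to be about $\varepsilon^{-1}\log n$. This is just small enough for polynomial time.

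The remaining work is to avoid any further loss, as even a factor $\log\log n$ in the number of bits would make the running time superpolynomial. In Section 4, we bound the number of close pairs of points on a short curve over all scales. In Section 5, we combine this bound with a random rotation of the grids to control the proxies needed along grid lines.

In Section 6.2, we apply the same tools to a continuous family of disks. In the *lawn mowing* problem, we are given a polygonal region and seek a shortest tour passing within distance $1$ of each of its points.

**Theorem 2.** *For a polygonal region with $n$ vertices and diameter $\Delta\ge3$, a lawn mowing tour of length at most $1+\varepsilon$ times the optimum can be computed in time $2^{O(1/\varepsilon^2)}\Delta^{O(1/\varepsilon)}n^{O(1)}$.*

Our arguments are specific to the plane. We do not know whether Theorem 1 holds for balls in $\mathbb R^3$, nor whether the exponent of $n$ can be made independent of $\varepsilon$.

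### 1.2 Other related work

**General neighborhoods.** Mata and Mitchell [22] gave an $O(\log n)$-approximation for connected regions in the plane. Some restriction on the shapes is needed for a PTAS, since the problem is APX-hard [5], even for segments of nearly equal length [15]. Approximation schemes are known for fat weakly disjoint regions in doubling metrics [8, 9] and for hyperplanes [1]. Neither result covers arbitrary overlapping disks.

**Lawn mowing.** Arkin, Fekete and Mitchell [2] proved that the problem is NP-hard and gave constant-factor approximations. We are not aware of an earlier approximation scheme.

**Techniques.** Our proxies adapt the approximation and counting of convex sets by Dudley [10] and Bronshtein [6]. Lemma 7 is an elementary relative of Jones's traveling salesman theorem [19]. Bounding a second moment by averaging over directions is a standard device in the study of projections [20]. The connectivity of the tour is handled entirely by Arora's method [4].

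## 2 Preliminaries

Disks are closed and may have radius $0$. For a disk $D$, we write $r(D)$ for its radius and $D^{+a}$ for the concentric disk of radius $r(D)+a$. A *tour* is a closed polygonal curve, which may cross or retrace itself. The length of a tour $T$ is $|T|$. A *detour* leaves a tour at some point and returns to the same point. We work in the real RAM with square roots, and all constants hidden by $O(\cdot)$ are absolute. By concavity of the square root, for vectors $v\neq0$ and $e$,

$$|v+e|\le |v|+\frac{\langle e,v\rangle}{|v|}+\frac{|e|^2}{2|v|}.\tag{1}$$

**Dissections.** Let $\Lambda$ be a power of two and let $J=\log_2(2\Lambda)$. A *shift* is a vector $a\in\{1,\dots,\Lambda\}^2$. It defines the *root*, the square of side $2\Lambda$ with lower left corner $(\frac12-a_1,\frac12-a_2)$. Splitting the root recursively into four equal squares, down to side $1$, gives the *cells* of the *dissection*.

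A cell of side $2^i$ has *level* $i$. The cells of level $0$ are the *leaves*, and their centers are integer points. The *cross* of a non-leaf cell is the union of the two segments that split it. The *level-$i$ grid* consists of the lines containing sides of cells of level $i$.

**Light tours.** Place $\mu$ equally spaced *portals* on each side of each cell, in addition to the corners. A tour is *$(\mu,\nu)$-light* if it crosses each side of each cell at most $\nu$ times, and only at portals. We use Arora's structure theorem with the dissection set up as in [21].

**Theorem 3 (Arora [4]).** *For $\varepsilon>0$, there are $\mu=O(\varepsilon^{-1}\log\Lambda)$ and $\nu=O(\varepsilon^{-1})$ with the following property. If $X\subseteq\{0,\dots,\Lambda\}^2$ lies on a tour of length $L$, then, for at least half of the shifts, some $(\mu,\nu)$-light tour through $X$ has length at most $(1+\varepsilon)L$.*

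Arora finds a shortest light tour by dynamic programming over *interfaces*. The interface of a tour at a cell lists the portals used and how they are paired by paths inside the cell, or states that the whole tour lies in the cell. Each cell has $(\mu\nu)^{O(\nu)}$ interfaces. The cost of an interface is obtained by minimizing over compatible interfaces of the four children. The set $X$ enters only at the leaves, where one needs to know whether the center must be visited.

## 3 Rings of proxies

Let $\sigma$ be an axis-parallel square with side $t$ and center $o$. Let $M\ge2$ be an integer and put $\alpha=t/M^2$. The *frame* of $\sigma$ is the boundary of the concentric square of side $4t$. The *marks* are the $16M$ points spaced $t/M$ apart along the frame, starting at a corner.

**Definition 4.** A *ring of order $M$* on $\sigma$ consists of one disk centered at each mark $z$, of radius $n_z\alpha$, where the $n_z$ are integers satisfying:

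- (R1) $3t/2\le n_z\alpha\le4t$;
- (R2) $|n_z-n_{z'}|\le M+1$ for consecutive marks $z,z'$;
- (R3) $n_{z'}-2n_z+n_{z''}\le3$ for consecutive marks $z',z,z''$ on one side of the frame.

These disks are the *proxies* of the ring. The *core* of a proxy is the concentric disk whose radius is smaller by $2\alpha$. The *price* of the ring is $64t/M$.

Every proxy lies within distance $7t$ of $o$, and every core has radius at least $t$. A tour meeting a proxy can reach its core by a detour of length at most $4\alpha$. The price of a ring therefore pays for one such detour per proxy.

**Lemma 5.** *There are $2^{O(M)}$ rings of order $M$ on $\sigma$, and they can be listed in time $2^{O(M)}$.*

*Proof.* Consider one side of the frame, and let $d_1,\dots,d_{4M}$ be the differences between consecutive values $n_z$ along it. By (R3), the sequence $d_l-3l$ is non-increasing. By (R2), its values lie in a fixed interval of length $O(M)$. There are $2^{O(M)}$ such integer sequences. By (R1), the first value $n_z$ on the side has at most $4M^2$ possibilities. The four sides together determine the ring. ∎

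**Lemma 6.** *Let $Y\subseteq\sigma$ be non-empty and compact, and let $n_z=\lceil\operatorname{dist}(z,Y)/\alpha\rceil$ for each mark $z$. These integers define a ring, called the ring of $Y$, and each of its proxies meets $Y$. Moreover, every disk of radius at least $16t$ that meets $Y$ contains the core of one of these proxies.*

*Proof.* Each proxy meets $Y$ by construction. The distance between a point of the frame and a point of $\sigma$ lies between $3t/2$ and $5t/\sqrt2$. As $\alpha\le t/4$, (R1) holds. The function $\operatorname{dist}(\cdot,Y)$ is $1$-Lipschitz and consecutive marks are $M\alpha$ apart, so (R2) holds.

For (R3), let $y\in Y$ be nearest to $z$. Apply (1) with $v=z-y$, first with $e=z'-z$ and then with $e=z''-z$. The linear terms cancel, and we obtain

$$\operatorname{dist}(z',Y)+\operatorname{dist}(z'',Y)\le2\operatorname{dist}(z,Y)+\alpha.$$

Rounding up adds less than $2\alpha$ to the left-hand side. This gives (R3).

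Now let $D$ be a disk with center $c$ and radius at least $16t$, and let $y\in D\cap Y$. If $|c-o|<4t$, then $D$ contains all the proxies. Otherwise, the segment $yc$ crosses the frame at a point $p$ with $|y-p|\ge t$ and $|p-c|\ge t$. Let $z$ be a mark with $|z-p|\le t/(2M)$. Apply (1) with $e=z-p$, first with $v=p-y$ and then with $v=p-c$. These two vectors point in opposite directions, so the linear terms cancel again and

$$|z-y|+|z-c|\le|y-c|+\alpha\le r(D)+\alpha.$$

Since $n_z\alpha\le|z-y|+\alpha$, it follows that $|z-c|+(n_z\alpha-2\alpha)\le r(D)$. Hence $D$ contains the core centered at $z$. ∎

## 4 Close pairs on a short curve

Let $X_0$ be a non-empty finite set lying on a tour of length at most $\Lambda$. We define nested subsets $N_1\supseteq N_2\supseteq\cdots$ of $X_0$. For $j\ge J$, let $N_j$ consist of one fixed point of $X_0$. For $j=J-1,\dots,1$, let $N_j$ be a maximal subset of $X_0$ that contains $N_{j+1}$ and has pairwise distances at least $2^j$. Every point of $X_0$ is then within distance $2^j$ of $N_j$.

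For an integer $l\ge0$, let $p(j,l)$ be the number of ordered pairs $(x,y)\in N_j^2$ with $|x-y|\le2^{j+l}$, where $x=y$ is allowed. A point of $N_j$ belongs to $O(2^l)$ such pairs if $X_0$ lies on a line, but to as many as $\Theta(4^l)$ in general. The next lemma shows that the second bound does not accumulate over the scales.

**Lemma 7.** *We have $2^j|N_j|\le2\Lambda$ for $1\le j\le J$. Moreover, for every $l\ge0$,*

$$\sum_{j=1}^{J}2^j\,p(j,l)=O\big((2^lJ+l\,4^l)\Lambda\big).$$

*Proof.* Let $\Phi_j$ be the length of a minimum Steiner tree for $N_j$. Then $\Lambda\ge\Phi_1\ge\Phi_2\ge\cdots\ge0$. The open disks of radius $2^{j-1}$ around the points of $N_j$ are disjoint. If $|N_j|\ge2$, the tree has length at least $2^{j-1}$ in each of them. This proves the first statement, which is immediate when $|N_j|=1$.

Fix $j$ and $l$, and partition the plane into half-open squares of side $R=2^{j+l}$. For such a square $S$, let $n_S=|N_j\cap S|$, so that $n_S\le4^{l+1}$. Call $S$ *heavy* if $n_S>68\cdot2^l$, and let $H_j$ be the number of points of $N_j$ in heavy squares. Two points at distance at most $R$ lie in equal or adjacent squares. Therefore,

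$$p(j,l)\le9\sum_S n_S^2\le9\big(68\cdot2^l|N_j|+4^{l+1}H_j\big).\tag{2}$$

For each heavy square $S$, let $S^*$ be the concentric closed square of side $2R$. We modify a minimum Steiner tree for $N_j$ as follows. Delete its part in the interiors of the squares $S^*$. Then add the boundary of each $S^*$, and join each point of $N_{j+l}\cap S^*$ to that boundary by a shortest segment.

The boundaries of two intersecting squares $S^*$ intersect, as the squares are congruent. Thus each component of their union has been replaced by a connected set containing its boundary. The resulting set is therefore connected, and it contains $N_{j+l}$.

The deletion saves at least $2^{j-1}H_j$. Each $S^*$ contains at most $9$ points of $N_{j+l}$, so the additions cost at most $17R$ per heavy square. There are at most $H_j/(68\cdot2^l)$ heavy squares, so the additions cost at most $2^{j-2}H_j$ in total. Hence

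$$2^{j-2}H_j\le\Phi_j-\Phi_{j+l}.$$

Summing over $j$ gives $\sum_j2^jH_j\le4l\Lambda$. Together with (2) and the first statement, this proves the lemma. ∎

## 5 Layouts

Throughout this section, $K\ge5$ is an integer and $B=2^K$. We first describe the information stored at one cell of a dissection.

Let $Q$ be a cell of level $i\ge1$, and put $j_0=\max\{0,i-K\}$ and $j_1=\max\{0,i-5\}$. A cell $\sigma\subseteq Q$ of level $j$ is *eligible* for $Q$ if $j_0\le j\le j_1$ and $\sigma$ is within distance $64\cdot2^j$ of the cross of $Q$. Every cell of level $j_1$ inside $Q$ is eligible. At most $260\cdot2^{i-j}$ cells of level $j$ are eligible, and so at most $520B$ cells are eligible in total.

**Definition 8.** A *plan* for $Q$ selects some eligible cells and attaches proxies to them as follows.

- To each selected cell of level at least $1$, it attaches the proxies of a ring on that cell.
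- To each selected leaf, it attaches a *pin*, namely the center of the leaf. We regard a pin as a proxy of radius $0$ that is its own core, with order $1$ and price $0$.

The orders of the rings and pins must sum to at most $2000B$.

In addition, each selected cell $\sigma$ of level $j=i-K\ge1$ has a *fence*, the set of points of the cross of $Q$ within distance $32\cdot2^j$ of $\sigma$. Its price is $300\cdot2^j$. The *price* of the plan is the total price of its rings and fences.

There are $2^{O(B)}$ ways to choose the selected cells and their orders. By Lemma 5, each cell therefore has $2^{O(B)}$ plans.

We next assign disks to cells. Given a disk $D$ meeting the root, start at the root. While the current cell is not a leaf and its cross misses $D$, move to the child that meets $D$. This child is unique by convexity. If we stop at a non-leaf cell, that cell is the *home* of $D$. In all other cases, $D$ has no home. Note that every point of $D$ in the root lies in the home of $D$.

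**Definition 9.** A *layout* assigns a plan to each non-leaf cell, subject to the following condition:

- (L) For each non-leaf cell $Q$, every proxy attached to $Q$ by the plan of an ancestor contains the core of some proxy of the plan for $Q$.

The *price* of a layout is the sum of the prices of its plans. The layout *serves* a disk $D$ if $D$ has a home $Q$, and $D$ either contains a core or meets a fence of the plan for $Q$.

**Lemma 10.** *Let $T$ be a tour through all pins of a layout of price $\pi$. By adding detours of total length at most $\pi$ to $T$, we obtain a tour meeting every disk served by the layout.*

*Proof.* We first make the tour meet every core, treating the proxies in increasing order of the level of the cell to which they are attached. The cores at level $0$ are the pins, which already lie on $T$. Consider a proxy attached to a cell of level at least $1$. By (L), it contains the core of a proxy attached to a cell of lower level. The current tour meets that core, and hence the proxy. We add a detour to the core of the proxy. These detours are paid for by the prices of the rings.

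Now consider the fence of a cell with side $t$ and center $o$. The tour meets a proxy attached to this cell, so it passes within distance $7t$ of $o$. The fence consists of at most two segments, both within distance $33t$ of $o$. Each can be traversed by a detour of length at most $40t+66t+40t$, so the price of the fence suffices.

The resulting tour meets every core and contains every fence. It therefore meets every served disk. ∎

**Lemma 11.** *Given a dissection, $n$ disks and an integer $q$, consider the pairs consisting of a layout that serves at least $q$ of the disks and a $(\mu,\nu)$-light tour through its pins. A pair minimizing price plus length can be found, if one exists, in time $\big(2^B(\mu\nu)^\nu n\Lambda\big)^{O(1)}$.*

*Proof.* The *label* of a cell $Q$ records the rings and pins that the plans of proper ancestors of $Q$ attach to cells $\sigma\subseteq Q$, including $\sigma=Q$.

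We first bound the number of labels. Let $Q$ have level $i$. If an ancestor contributes to the label, its cross is within distance $64\cdot2^i$ of $Q$. That cross lies on two lines of the level-$i$ grid, and different ancestors use different lines. At most $260$ lines of this grid are within distance $64\cdot2^i$ of $Q$. Thus at most $260$ ancestors can contribute, and they are determined by $Q$. It follows that $Q$ has $2^{O(B)}$ labels.

We keep a table entry for each cell $Q$, label, interface and integer $0\le q'\le n$. It stores the minimum total of the prices of the plans inside $Q$ and the length of the tour inside $Q$. The minimum is subject to the given label and interface, and to serving exactly $q'$ of the disks whose home is contained in $Q$.

At a leaf, the label tells us whether the center is a pin, so the entry is computed as in Arora's algorithm. At a non-leaf cell $Q$, we try every plan. The label and the plan allow us to check (L) at $Q$ and to count the served disks with home $Q$. They also determine the labels of the children. We then minimize over compatible interfaces and counts for the four children.

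The answer is the best entry at the root with empty label, with the whole tour inside, and with $q'\ge q$. Since there are $O(\Lambda^2)$ cells, the running time follows. ∎

### 5.1 Layouts of small price

Let $\omega=(\Lambda/2,\Lambda/2)$. A *placement* consists of an integer $u\in\{0,\dots,B-1\}$ and a shift $a$. Under this placement, we rotate all points and disks about $\omega$ by the angle $2\arctan(u/B)$ and use the dissection with shift $a$.

**Theorem 12.** *Let $X_0$ be a non-empty finite set that lies on a tour of length at most $\Lambda$ and within distance $\Lambda/2$ of $\omega$. For each placement, let $X$ be obtained by moving each rotated point of $X_0$ to a nearest integer point. For each placement there is a layout such that:*

1. *all its pins belong to $X$;*
2. *it serves every disk that contains a disk of radius $2$ centered at a point of $X_0$.*

*Moreover, for a uniformly random placement, the expected price of this layout is $O\big((J/B+B^{-1/2})\Lambda\big)$.*

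We first explain the choice of the layout. A disk of radius about $t$ should be served by a ring on a cell of side about $t$. If its home is much larger, many such cells may lie along the cross, and their rings must share the budget of a single plan. With $m$ such cells, each ring has order about $B/m$, for a total price of about $tm^2/B$. We therefore need a bound on the second moment of $m$. A large value of $m$ has two possible causes. The tour may run parallel to the cross, which the rotation makes unlikely. Alternatively, it may fill the cell densely, which Lemma 7 controls.

*Proof of Theorem 12.* Fix a placement and a cell $Q$ of level $i\ge1$. The plan for $Q$ selects all eligible cells containing a point of $X$. Let $m(Q,j)$ be the number of selected cells of level $j$. For a selected cell $\sigma$ of level $j\ge1$, put $k=i-j$ and attach the ring of $X\cap\sigma$ of order

$$M=\max\left\{2,\left\lceil\frac{B}{2^{k/4}\,m(Q,j)}\right\rceil\right\}.$$

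The orders sum to at most $2\cdot520B+\sum_{k\ge0}B2^{-k/4}\le2000B$, so this is a plan. All its pins belong to $X$.

**Claim 13.** *These plans form a layout satisfying statement 2.*

*Proof.* Let $Q$ have level $i\ge1$, and let $D$ be a disk containing a point $x\in X\cap Q$. Suppose that $D$ meets the cross of $Q$ or that $r(D)\ge2^i$. We show that $D$ contains a core of the plan for $Q$, or else $r(D)<2^i$ and $D$ meets a fence of this plan.

Let $j$ be the largest integer in $[j_0,j_1]$ with $16\cdot2^j\le r(D)$. If there is none, let $j=j_0$. Let $\sigma$ be the cell of level $j$ containing $x$. If $j=j_1$, then $\sigma$ is eligible. If $j<j_1$, then $r(D)<32\cdot2^j\le2^{i-1}$. In that case $D$ meets the cross, so $x$ is within distance $64\cdot2^j$ of it and $\sigma$ is again eligible. Hence $\sigma$ is selected. There are three cases.

- If $j=0$, then $D$ contains the pin $x$.
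- If $j\ge1$ and $r(D)\ge16\cdot2^j$, then $D$ contains a core by Lemma 6.
- Otherwise, $j=i-K\ge1$ and $r(D)<16\cdot2^j<2^i$. Then $D$ meets the cross within distance $32\cdot2^j$ of $x$, and so it meets the fence of $\sigma$.

A proxy attached to $Q$ contains a point of $X\cap Q$ by Lemma 6, and has radius at least $2^i$ by (R1). Thus (L) holds.

A disk as in statement 2 contains an entire leaf centered at a point $x\in X$. It meets the cross of the parent of that leaf, so it has a home, and this home contains $x$. By the above, the disk is served. ◁

It remains to bound the expected price. Take the sets $N_j$ of Section 4 for $X_0$, chosen independently of the placement and rotated along with $X_0$. Rings and fences occur only on selected cells of level $j\ge1$. For these, the difference $k$ between the level of $Q$ and $j$ satisfies $5\le k\le K$. Below, $\sum_Q$ ranges over the cells of level $j+k$, and $\sum_j$ ranges over $1\le j\le J-k$.

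**Claim 14.** *For $5\le k\le K$,*

$$\mathbb E\sum_j2^j\sum_Qm(Q,j)=O(2^{-k}J\Lambda)\qquad\text{and}\qquad\mathbb E\sum_j2^j\sum_Qm(Q,j)^2=O\big((k2^{-k}J+k)\Lambda\big).$$

*Proof.* Fix $j$ and put $t=2^j$. Every selected cell of level $j$ is within distance $2t$ of a point of $N_j$. Choose one such point as its representative. A point represents $O(1)$ cells. Each representative is within distance $68t$ of one of the two lines of the cross of $Q$, and these lines belong to the level-$(j+k-1)$ grid.

Fix the rotation. The shift is uniform modulo $2^{j+k-1}$, so a given point is within distance $68t$ of this grid with probability $O(2^{-k})$. The first bound now follows from $2^j|N_j|\le2\Lambda$.

For the second bound, split the cells counted by $m(Q,j)$ into two groups, according to the line of the cross to which they are close. Then $m(Q,j)^2$ is at most twice the number of ordered pairs of cells in a common group. Consequently, $\sum_Qm(Q,j)^2=O(Z)$, where $Z$ counts the pairs $(x,y)\in N_j^2$ such that $|x-y|\le2^{j+k+1}$ and both points are within distance $68t$ of a common line of the level-$(j+k-1)$ grid.

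Consider a pair with $2^{j+l-1}<|x-y|\le2^{j+l}$, where $1\le l\le k+1$. It is counted in $Z$ only if the rotated vector $x-y$ makes an angle $O(2^{-l})$ with a coordinate axis. The $B$ rotation angles lie in $[0,\pi/2)$ and are at least $1/B$ apart. Since $l\le K+1$, this event has probability $O(2^{-l}+1/B)=O(2^{-l})$. Given the rotation, $x$ is close to the grid with probability $O(2^{-k})$. Hence the pair is counted with probability $O(2^{-k-l})$. The same bound holds with $l=0$ for pairs at distance at most $2^j$.

It follows that $\mathbb EZ=O\big(\sum_{l=0}^{k+1}2^{-k-l}p(j,l)\big)$. Multiplying by $2^j$, summing over $j$ and applying Lemma 7, we obtain

$$O\Big(\sum_{l=0}^{k+1}2^{-k-l}\,(2^lJ+l\,4^l)\Lambda\Big)=O\big((k2^{-k}J+k)\Lambda\big).\qquad◁$$

Fences occur only for $k=K$. By the first bound of Claim 14, their expected total price is $O(J\Lambda/B)$.

The rings on cells of level $j$ in the plan for $Q$ have total price

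$$m(Q,j)\cdot\frac{64\cdot2^j}{M}\le\frac{64\cdot2^{k/4}}{B}\,2^j\,m(Q,j)^2.$$

By the second bound of Claim 14, the expected total price of all rings is

$$O\Big(\frac{\Lambda}{B}\sum_{k=5}^{K}2^{k/4}\big(k2^{-k}J+k\big)\Big)=O\Big(\frac{\Lambda}{B}\big(J+KB^{1/4}\big)\Big).$$

Since $K=O(B^{1/4})$, the theorem follows. ∎

## 6 PTASes

### 6.1 Tours meeting a prescribed number of disks

We use two consequences of Helly's theorem. First, the lowest point of a non-empty intersection of disks is the lowest point of the intersection of at most two of them. To see this, apply Helly's theorem to the disks together with the open half-plane below that point. Second, the least radius of a disk meeting all members of a finite family of disks is attained by a subfamily of at most three. To see this, apply Helly's theorem to the disks enlarged by a common amount.

*Proof of Theorem 1.* We may assume that $\varepsilon\le1/4$. It suffices to obtain the ratio $1+O(\varepsilon)$. Let $\mathsf{OPT}$ be the length of an optimal tour, and number the disks so that this tour meets $D_1,\dots,D_q$ at points $x_1,\dots,x_q$.

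If $\mathsf{OPT}=0$, we find an optimal tour by testing the lowest point of each intersection of at most two disks. Assume then that $\mathsf{OPT}>0$. Let $\Lambda$ be the least power of two that is at least $4n/\varepsilon$, and let $B$ be the least power of two that is at least $\max\{32,J/\varepsilon,\varepsilon^{-2}\}$.

**Finding the scale.** Let $R^*$ be the least radius of a disk meeting $D_1,\dots,D_q$. The optimal tour lies within distance $\mathsf{OPT}/2$ of $x_1$, and a star from the center of a smallest such disk gives a feasible tour. Hence $2R^*\le\mathsf{OPT}\le2nR^*$. There are $O(n^3)$ candidates for $R^*$, one for each set of at most three disks. By trying $O(n^3\log n)$ scalings, we may therefore assume that

$$\Lambda/4\le\mathsf{OPT}\le\Lambda/2.$$

**Finding the location.** For $i\le q$, let $w_i$ be an integer vector nearest to $x_i-x_1$. Then $|w_i|\le\Lambda/4+1\le\Lambda/2$. The translated disks $D_i^{+1}-w_i$ all contain $x_1$. Let $p$ be the lowest point of their intersection, and let $p'$ be an integer point nearest to $p$.

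The point $p$ is determined by at most two pairs $(D_i,w_i)$. Thus $p'$ belongs to a list of $O(n^2\Lambda^4)$ candidates, which we can compute. We try each candidate and translate the instance so that it becomes $\omega$.

For the correct candidate, let $X_0=\{\omega+w_i:i\le q\}$. This set lies within distance $\Lambda/2$ of $\omega$, on a tour of length at most $\mathsf{OPT}+2n\le\Lambda$. Moreover, $\omega+w_i\in D_i^{+2}$, so $D_i^{+4}$ contains the disk of radius $2$ centered at $\omega+w_i$.

**The algorithm.** Take $\mu$ and $\nu$ as in Theorem 3. For each scaling, candidate and placement, apply Lemma 11 to the disks $D_1^{+4},\dots,D_n^{+4}$. If it returns a pair, apply Lemma 10 to obtain a tour meeting at least $q$ enlarged disks. Then add a detour of length at most $8$ for each of these disks to reach the original disk. Every tour obtained in this way is feasible. Undo the transformations and return the shortest one.

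**Approximation ratio.** Consider the correct scaling and candidate, and choose a placement uniformly at random. The set $X$ of Theorem 12 is contained in $\{0,\dots,\Lambda\}^2$ and lies on a tour of length at most $\mathsf{OPT}+4n$. By Theorem 3, with probability at least $1/2$, some light tour through $X$ has length at most $(1+\varepsilon)(\mathsf{OPT}+4n)$.

The layout of Theorem 12 serves $D_1^{+4},\dots,D_q^{+4}$ and has its pins in $X$. By the choice of $B$, its expected price is $O(\varepsilon\Lambda)$. By Markov's inequality, its price is $O(\varepsilon\Lambda)$ with probability at least $3/4$.

Both events therefore hold for some placement. For that placement, the algorithm obtains a tour of length at most

$$(1+\varepsilon)(\mathsf{OPT}+4n)+O(\varepsilon\Lambda)+8n.$$

Since $n\le\varepsilon\Lambda$ and $\Lambda\le4\,\mathsf{OPT}$, this is $(1+O(\varepsilon))\mathsf{OPT}$.

**Running time.** There are $(n/\varepsilon)^{O(1)}$ choices of scaling, candidate and placement. We have $B=O(\varepsilon^{-1}\log n+\varepsilon^{-2})$ and $(\mu\nu)^\nu=(\varepsilon^{-1}\log\Lambda)^{O(1/\varepsilon)}$. By Lemma 11, the total running time is $2^{O(1/\varepsilon^2)}n^{O(1/\varepsilon)}$. ∎

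### 6.2 Lawn mowing

*Proof of Theorem 2.* Again, we may assume that $\varepsilon\le1/4$, and it suffices to obtain the ratio $1+O(\varepsilon)$. Let $F$ be the region and $\mathsf{OPT}$ the optimal length. Note that $\mathsf{OPT}\ge2(\Delta-2)\ge2$.

Put $\delta=\varepsilon^2$ and lay down a grid of side $\delta/2$. Choose one point of $F$ in each grid square meeting $F$. Apply Theorem 1 to the $O(\Delta^2/\varepsilon^4)$ unit disks centered at these points, requiring all of them to be met. We obtain a tour $T$ with $|T|\le(1+\varepsilon)\mathsf{OPT}$ that passes within distance $1+\delta$ of every point of $F$.

Now lay down a grid of side $t=1/16$. The tour $T$ meets $O(|T|+1)$ of its squares. For each such square $\sigma$, take the ring of $T\cap\sigma$ of order $M=\lceil1/\varepsilon\rceil$. For each proxy, add a detour to the disk obtained by decreasing the radius of its core by $\delta$. This disk exists because $\delta\le t$. Each detour has length $O(\varepsilon^2)$, and there are $16M$ detours per square. The total added length is therefore $O(\varepsilon(|T|+1))=O(\varepsilon\,\mathsf{OPT})$.

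Let $c\in F$. The disk of radius $1+\delta$ centered at $c$ meets $T$ in some square $\sigma$. By Lemma 6, it contains a core of the ring on $\sigma$. The unit disk centered at $c$ then contains the corresponding shrunken core, which the new tour meets. Hence the new tour is feasible. The running time follows from Theorem 1. ∎
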